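\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}{Question}[section]
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\newtheorem*{rem}{Remark}

\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dr}{\operatorname{DR}}
\newcommand{\ic}{\operatorname{IC}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
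\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tS}{\widetilde{S}}

\begin{document}
\setcounter{tocdepth}{1}

\title[Local decomposition of fibrations on symplectic varieties]{A local decomposition theorem for fibrations on holomorphic symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe arbitrary projective fibrations on holomorphic symplectic varieties, which may be singular and non-compact. Near any fiber, and up to a finite quasi-\'etale cover, such a fibration is a product of irreducible symplectic varieties, an equidimensional coisotropic fibration whose general fiber is covered by an abelian variety, and a crepant partial resolution of a symplectic cone. If the general fiber is isotropic, only a Lagrangian fibration and a crepant partial resolution occur. This is a relative Beauville--Bogomolov decomposition and a non-compact counterpart of Matsushita's fiber space theorem. The main step is a splitting theorem for Poisson structures on klt singularities. As applications, we factor every fibration into a semismall contraction and an equidimensional map, and we compute its perverse-Hodge complexes from those of the factors.
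\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{1.1 Fibrations on holomorphic symplectic varieties}
By a \textit{fibration} we mean a projective surjective morphism $f:X\to Y$ of normal varieties with connected fibers. When $X$ is a holomorphic symplectic variety in the sense of Beauville \cite{Bea00}, two kinds of fibrations have been studied in depth. The first kind consists of Lagrangian fibrations, such as the Hitchin map. The second consists of symplectic resolutions and their partial versions, such as the Springer resolution. Both have a very special Hodge theory, and Xin \cite{Xin25} combined the two to extend the perverse-Hodge symmetry of Shen--Yin and Schnell \cite{SY23,Sch23} to a class of singular varieties.

This leaves a basic question: what other fibrations are there? If $X$ is projective and irreducible symplectic, there are none apart from the constant map, by Matsushita's theorem \cite{Mat99}. Its proof rests on the Beauville--Bogomolov--Fujiki form. It therefore says nothing in the setting of \cite{Sch23,Xin25}, where $X$ may be just a neighborhood of one fiber. We answer the question in that setting.

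\subsection*{1.2 The local decomposition theorem}
Call a fibration $\mu:M\to B$ on a symplectic variety \textit{coisotropic} if the functions pulled back from $B$ Poisson commute. Equivalently, its general fiber is coisotropic. A finite surjective map of normal spaces is \textit{quasi-\'etale} if it is \'etale in codimension one.

\begin{thm}[Local decomposition, \S\ref{sec.main}]\label{main}
Let $f:X\to Y$ be a fibration on a symplectic variety $(X,\sigma)$, and let $y\in Y$. After passing to analytic germs at $y$ and along $f^{-1}(y)$, there is a commutative diagram
$$\begin{tikzcd}
K\times M\times \tS \arrow[r] \arrow[d,"\mu\times\rho"'] & X \arrow[d,"f"]\\
B\times S \arrow[r] & Y
\end{tikzcd}$$
in which the upper arrow is quasi-\'etale, the lower arrow is finite, and $\sigma$ pulls back to a sum of symplectic forms on the three factors. Here:
\begin{enumerate}
\item $K$ is a product of projective irreducible symplectic varieties.
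\item $\mu:M\to B$ is an equidimensional coisotropic fibration, and its general fiber is a quasi-\'etale quotient of an abelian variety.
\item $S$ is a conical symplectic singularity, and $\rho:\tS\to S$ is projective, bimeromorphic and crepant.
\end{enumerate}
If $\sigma$ vanishes on the general fiber of $f$, then $K$ is a point and $\mu$ is a Lagrangian fibration. If $X$ is smooth, then the cover is \'etale and $\rho$ is a symplectic resolution.
\end{thm}

There is no hypothesis on the singularities of the fiber over $y$, and no group action is assumed. For $Y$ a point, the statement amounts to the Beauville--Bogomolov decomposition of a projective symplectic variety. For $f$ the identity, it amounts to Kaledin's conjecture that symplectic singularities are conical. Our proof uses the solutions \cite{HP19,XZ26} of these two extreme cases. Example \ref{sharp} shows that the cover, the word ``coisotropic'' and the projectivity cannot simply be dropped.

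\subsection*{1.3 Poisson structures on the base}
The base $Y$ inherits a Poisson bracket. Integration over the fibers produces a closed holomorphic $2$-form on $Y_{\reg}$ that restricts to the symplectic form on every leaf. We call such a form a \textit{calibration}. The core of the paper is the following splitting theorem.

\begin{thm}[Poisson splitting, Theorem \ref{poisson}]\label{intropoisson}
Let $(Y,y)$ be an algebraic singularity of klt type with a Poisson structure that admits a calibration. Then $(Y,y)$ is analytically Poisson isomorphic to $(B\times S)/G$, where $B$ is a normal germ with zero bracket, $S$ is a conical symplectic singularity, and $G$ is a finite group acting diagonally.
\end{thm}

At the outset it is not even clear that the leaves are closed near $y$. We first treat cones, by splitting the Euler field into a part along the leaves and a transverse part. We then degenerate $Y$ to a cone and lift the first part back to a contracting vector field on $Y$. The degeneration introduces a finite group. This group acts freely in codimension two, because a symplectic automorphism of finite order fixes no divisor, and this lets us remove it.

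\subsection*{1.4 Applications}
The first application unifies the equidimensionality of Lagrangian fibrations \cite{Mat00} and the semismallness of symplectic resolutions \cite{Kal06}.

\begin{thm}[Canonical factorization, Theorem \ref{factor}]\label{introfactor}
Let $f:X\to Y$ be a fibration on a symplectic variety, with general fiber of dimension $d$. Then $f$ is canonically the composition of a semismall crepant contraction $X\to X_1$ and an equidimensional map $X_1\to Y$ of complex spaces. We have
$$\dim X\times_YX=\dim X+d.$$
If $Y$ is smooth, then $f$ is flat.
\end{thm}

The second application is Corollary \ref{PH}. It expresses the decomposition theorem and the perverse-Hodge complexes of any fibration through those of a coisotropic fibration and a crepant contraction. For isotropic fibers, this reduces their study to Lagrangian fibrations and crepant partial resolutions.

\subsection*{1.5 Connection to other works}
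For compact varieties, the decomposition theorem is due to Beauville and Bogomolov \cite{Bea83}, and in the singular case to Druel, Greb--Guenancia--Kebekus and H\"oring--Peternell \cite{Dru18,GGK19,HP19}. A singular version of Matsushita's theorem is in \cite{Schw20}. Near a smooth isotropic fiber, Theorem \ref{main} is a holomorphic form of the action-angle theorem for non-commutatively integrable systems \cite{DD87}. Singular fibers of non-compact Lagrangian fibrations are studied in \cite{Sch23,dCKS26}. We know of no published structure theorem near singular fibers for general fibrations.

Our calibrations are a special case of the subcalibrations of Frejlich and M\u{a}rcu\c{t}. Druel, Pereira, Pym and Touzet \cite{DPPT22} constructed subcalibrations by Hodge theory and used them to split compact K\"ahler Poisson manifolds along compact leaves. Theorem \ref{intropoisson} is a local and singular analogue of their result.

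When the bracket is non-degenerate, Theorem \ref{intropoisson} is Kaledin's conjecture. This was proved by Namikawa--Odaka \cite{NO25} in a smoothable projective setting, and by Xu--Zhuang \cite{XZ26} in general. We follow their plan of combining a degeneration with Namikawa's rigidity, and the estimate of Xu--Zhuang on differential forms is an essential input.

\subsection*{1.6 Organization}
In \S\ref{sec.prelim} we collect the results that we quote. In \S\ref{sec.cal} we construct the calibration on the base and prove Theorem \ref{intropoisson} for cones. The general case is in \S\ref{sec.local}. We prove Theorem \ref{main} in \S\ref{sec.main} and give the applications in \S\ref{sec.app}.

\textbf{Notations and set up}. We work over $\CC$. The data $(X,\sigma,f)$ are algebraic. The factors $M$, $B$, $\tS$ are complex spaces, and we shrink representatives of germs freely. A \textit{cone} is a normal affine variety whose coordinate ring is graded by non-negative rational numbers, with $\CC$ in degree zero. Its Euler field is denoted by $E$. A \textit{symplectic cone} is a cone which is a symplectic variety with a homogeneous form. For a Poisson bivector $\pi$ and a $1$-form $\alpha$ we put $H_\alpha=\pi(\alpha,\cdot)$ and $H_g=H_{dg}=\{g,\cdot\}$. On a symplectic variety, $i_{H_g}\sigma=-dg$ and $\sigma(H_g,H_h)=\{g,h\}$.

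\section{Preliminaries}\label{sec.prelim}

\subsection{Reflexive forms}
A reflexive form on a normal space is a holomorphic form on its regular locus. On a space with rational singularities, reflexive forms extend to every resolution. They pull back along arbitrary holomorphic maps between such spaces, functorially and compatibly with $d$ and $\wedge$ \cite[Corollary 1.8 and Theorem 14.1]{KS21}. In particular, a symplectic variety is the same as a space with rational singularities and a symplectic form on its regular locus.

A vector field on the regular locus of a normal space $Y$ extends to a derivation of $\cO_Y$. It \textit{vanishes at $z$} if it maps $\cO_{Y,z}$ into $\fm_z$.

\begin{lem}\label{forms}
Let $Y$ have rational singularities.
\begin{enumerate}
\item If a vector field $\xi$ vanishes at $z$ and $\alpha$ is a reflexive $1$-form, then the function $\alpha(\xi)$ vanishes at $z$.
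\item If $Y$ is a cone, every non-zero homogeneous reflexive $p$-form with $p\ge1$ has positive weight.
\item Closed reflexive $2$-forms are locally exact.
\item Let $Z\supset Y_{\mathrm{sing}}$ be analytic of codimension at least two. A Weil divisor whose class in $H^2(Y\setminus Z,\QQ)$ is zero is locally $\QQ$-Cartier.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Pull $\alpha$ back by the local flow $\Delta\times Y\to Y$ of $\xi$, and restrict to $\Delta\times\{z\}$. The result is $\alpha(\xi)(z)\,du$, where $u$ is the coordinate on $\Delta$. It is zero since the flow is constant on $\Delta\times\{z\}$.

(2) Pull back by the action $\mathbb A^1\times Y\to Y$, which is constant on $\{0\}\times Y$.

For (3) and (4), let $Y$ be a small Stein neighborhood of a point and $\widetilde Y\to Y$ a projective resolution, retracting onto its central fiber $F$. Since $H^i(\widetilde Y,\cO)=0$ for $i>0$, we have $\operatorname{Pic}(\widetilde Y)=H^2(\widetilde Y,\ZZ)=H^2(F,\ZZ)$.

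A numerically trivial line bundle on $F$ has torsion Chern class. Hence a class in $H^2(\widetilde Y,\CC)$ that vanishes on all curves of $F$ is zero. This applies to the class of a closed holomorphic $2$-form. The obstruction to its exactness lies in $H^1(\widetilde Y,\Omega^1_{\mathrm{closed}})$, which injects into $H^2(\widetilde Y,\CC)$. This proves (3).

For (4), choose $\widetilde Y\to Y$ to be an isomorphism outside $Z$, with the preimage of $Z$ a divisor. The class of the strict transform is a rational combination of exceptional divisors. So a multiple of the given divisor is principal.
\end{proof}

\subsection{Symplectic and klt singularities}
A symplectic variety has a canonical stratification by symplectic manifolds, and it is locally the product of a stratum and a transversal slice \cite[Theorem 2.3]{Kal06}, \cite[Theorem 3.4]{BL22}. The form on a stratum is the pullback of $\sigma$.

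A variety $Y$ is of \textit{klt type} if locally $(Y,\Delta)$ is klt for some $\Delta\geq 0$. It then has rational singularities. A symplectic variety is klt with trivial canonical class. So the base of a fibration on it is of klt type, by the canonical bundle formula \cite{Kaw98,Amb05}. We will use the following three theorems.

\begin{thm}[\cite{Bra21}]\label{braun}
The regular locus of a germ of klt type has finite fundamental group.
\end{thm}

\begin{thm}[\cite{Nam11}, \S5; see also \cite{Los22}, Proposition 2.12]\label{namikawa}
For a symplectic cone $S$, the space of first order Poisson deformations of $S$ has no non-zero $\CC^*$-invariant vector.
\end{thm}

Let $v$ be a valuation that is monomial for a normal crossing divisor on a resolution of $W$, and let $\eta$ be a reflexive form on $W$. Write $A_\eta(v)$ for the minimum of $v$ on the coefficients of $\eta$ in a basis of logarithmic forms. It is a piecewise linear function of the weights of $v$, with integer coefficients, and $A_{\eta\wedge\eta'}\ge A_\eta+A_{\eta'}$. For a generator of the canonical sheaf it is the log discrepancy $A_W(v)$.

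\begin{thm}[\cite{XZ26}, Theorems 1.6(2) and 2.1]\label{xz}
Let $(W,o)$ be an algebraic klt singularity of dimension $N$. Its normalized volume has a minimizer $v$, unique up to scaling. The valuation $v$ is quasi-monomial, and $\gr_v\cO_{W,o}$ is finitely generated with klt spectrum. Every non-zero reflexive $p$-form $\eta$ satisfies
$$A_\eta(v)\ge \frac pN\,A_W(v).$$
\end{thm}

We choose the resolution so that the weights of $v$ are rationally independent. Fix finitely many functions whose initial forms generate $\gr_v$. If $w$ is a monomial valuation with weights close enough to those of $v$, then there is an isomorphism $\gr_w\cong\gr_v$ matching the initial forms of these functions \cite[Lemma 2.10]{LX18}.

\section{Calibrated Poisson structures}\label{sec.cal}

\subsection{The calibration on the base}

\begin{defn}
A \textbf{calibration} of a normal Poisson space $(Y,\pi)$ is a closed reflexive $2$-form $\tau$ with $\tau(H_g,H_h)=\{g,h\}$ for all local functions $g,h$.
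\end{defn}

Given $\tau$, the formula $Q(\xi)=-H_{i_\xi\tau}$ defines an endomorphism of the tangent sheaf, and $Q(H_\alpha)=H_\alpha$. So $Q$ is a projector onto the sheaf $\cF$ spanned by the Hamiltonian fields on $Y_{\reg}$. In particular, $\pi$ has constant rank $2l$ on $Y_{\reg}$, and $\tau$ restricts to the symplectic form of each leaf. We record two facts.
\begin{itemize}
\item[(Q1)] If $\xi$ vanishes at $z$, so does $Q(\xi)$, provided that $Y$ has rational singularities. Indeed $Q(\xi)(h)=-(i_{H_h}\tau)(\xi)$, and Lemma \ref{forms}(1) applies.
\item[(Q2)] If $d\theta=s\tau$ and $\xi=-H_\theta$, then $L_\xi\pi=-s\pi$. Indeed $\xi$ is tangent to the leaves, and $i_\xi\tau=\theta$ on each leaf.
\end{itemize}

\begin{prop}\label{calibration}
Let $f:X\to Y$ be a fibration on a symplectic variety, with $Y$ affine. Then the Poisson bracket on $\cO_Y=f_*\cO_X$ has a holomorphic calibration.
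\end{prop}
\begin{proof}
Let $\hat f:\hat X\to Y$ be the composition with a projective resolution, and let $\omega$ be a K\"ahler form on $\hat X$. Let $F$ be a general fiber of $\hat f$, let $d$ be its dimension, and let $2k$ be the generic rank of $\sigma|_F$. The number $c=\int_F\sigma^k\bar\sigma^k\omega^{d-2k}$ is positive and independent of $F$. Put
$$\tau=\frac1{(k+1)c}\,\hat f_*\big(\sigma^{k+1}\wedge\bar\sigma^k\wedge\omega^{d-2k}\big).$$
This is a closed current of type $(2,0)$ on $Y_{\reg}$, hence a closed holomorphic form.

We compute $\tau(H_g,H_h)$ at a general point, using the lifts $H_{f^*g}$ and $H_{f^*h}$ on a dense open subset of $F$. The forms $\sigma^{k+1}$, $i_{H_{f^*g}}\sigma$ and $i_{H_{f^*h}}\sigma$ restrict to zero on $F$. So the only term that survives is the one in which both fields are contracted into the same factor $\sigma$. This term is $(k+1)\{g,h\}\sigma^k\bar\sigma^k\omega^{d-2k}$.
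\end{proof}

\subsection{The graded case}
The next lemma is a local version of the vanishing of characteristic classes for a split tangent bundle, as in \cite{Bea00b}.

\begin{lem}\label{residue}
Let $S$ be a cone with rational singularities and $Q$ a projector on its tangent sheaf. Suppose $Q(\xi)=\xi$ for a vector field $\xi$ of weight zero whose semisimple part is $E$. Then $Q$ is the identity.
\end{lem}
\begin{proof}
Let $c=\dim S\geq 1$. Choose $m$ such that the functions of degree $m$ have only the vertex as a common zero. The operator $\xi-m$ is nilpotent on these functions. Choose a basis $(h_i)$ in which its matrix is very small, and put $\psi=\sum|h_i|^2$. Then $\xi(\psi)/\psi$ is uniformly close to $m$. Define
$$\alpha_0=\partial\psi/\xi(\psi),\qquad \alpha_1=\alpha_0\circ Q,\qquad \alpha=(1-u)\alpha_0+u\alpha_1\quad(0\le u\le 1).$$
Away from the vertex these are combinations of reflexive forms with smooth coefficients. So they are smooth near a regular level set $\Sigma$ of $\psi$ in a resolution of $S$. The hypersurface $\Sigma$ is compact.

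Let $\delta=\bar\partial+d_u$ and $\Omega=\alpha\wedge(\delta\alpha)^{c-1}$. Since $\Omega$ has top holomorphic degree, $d\Omega=(\delta\alpha)^c$. From $\alpha(\xi)=1$ we get $i_\xi\delta\alpha=0$. Contraction with $\xi$ is generically injective in top holomorphic degree, so $d\Omega=0$. By Stokes' theorem, $\int_\Sigma\Omega$ takes the same value at $u=0$ and at $u=1$.

If $Q$ has rank less than $c$, then $\Omega$ vanishes at $u=1$. At $u=0$ it equals $\xi(\psi)^{-c}\,\partial\psi\wedge(\bar\partial\partial\psi)^{c-1}$. Up to a constant, the second factor is a non-negative volume form on $\Sigma$. It is not identically zero, because the map $(h_i)$ is finite. The first factor has positive real part. So the integral is non-zero, and $Q$ has rank $c$.
\end{proof}

\begin{prop}\label{graded}
Let $Y=\Spec R$ be a cone with rational singularities. Let $\pi\ne0$ be a Poisson structure of weight $-s$ with a calibration $\tau$ of weight $s$. Then there is a graded Poisson isomorphism
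$$Y\cong(B\times S)/\Gamma,$$
where $B$ is a cone with rational singularities and zero bracket, and $S$ is a symplectic cone. The finite group $\Gamma$ acts faithfully on $B$, and freely in codimension one on $S$. The semisimple part of $Q(E)$ is the Euler field of the factor $S$.
\end{prop}
\begin{proof}
Put $E'=Q(E)$ and $E''=E-E'$. Both have weight zero, so they act on the finite-dimensional graded pieces of $R$. Since $d(i_E\tau)=s\tau$, (Q2) gives $L_{E'}\pi=-s\pi$. Thus $E''$ preserves $\pi$, and so does its semisimple part $D$.

\textbf{Step 1}: \textit{The eigenvalues of $D$ are non-negative rational numbers.}
Decompose $R=\bigoplus R_\chi$ under the torus generated by $E$ and $D$. Take an extremal ray of the cone of weights. The sum of the $R_\chi$ on this ray is a quotient ring of $R$. It defines a positive-dimensional conic subvariety, stable under $E''$. By Borel's fixed point theorem on its projectivization, it contains a point $z\neq0$ at which $E''-cE$ vanishes for some $c\in\CC$. Evaluating functions at $z$ shows that $c=\chi(D)/\chi(E)$ for $\chi$ on the ray.

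By (Q1), both $cE'$ and $(1-c)E''$ vanish at $z$. Since $E=E'+E''$ does not vanish at $z$, we get $c\in\{0,1\}$. Every weight is a non-negative rational combination of extremal ones, and the claim follows.

\textbf{Step 2}: \textit{The cone $T=\Spec R^D$ is symplectic of dimension $2l$.}
It has rational singularities by \cite{Bou87}, and the map $r:Y\to T$ is Poisson. By Step 1, $D$ generates an action of the multiplicative monoid $\mathbb A^1$, in which $0$ acts as a retraction onto $T\subset Y$. Let $\tau_T$ be the restriction of $\tau$ to $T$. By functoriality, $r^*\tau_T$ is the component of $\tau$ of $D$-weight zero. Since $D$ preserves $\pi$, this component is again a calibration.

Hence $dr$ is generically injective on $\cF$. It follows that the bracket on $T$ has rank $2l$ and is calibrated by $\tau_T$. The field $E'$ descends to a field on $T$ that is tangent to the leaves and has semisimple part $E$. Lemma \ref{residue} gives $\dim T=2l$.

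\textbf{Step 3}: \textit{Splitting over $T_{\reg}$.}
Each eigenspace of $D$ is a finite graded $\cO(T)$-module. Over $T_{\reg}$ it has the flat connection $\nabla_{H_h}=\{h,\cdot\}$, so it is locally free there. Let $S^\circ\to T_{\reg}$ be the universal cover. Its group $\Gamma$ is finite by Theorem \ref{braun}, and it extends to a quasi-\'etale map of symplectic cones $S\to T$.

On $S^\circ$, each of these bundles is trivialized by its flat sections. They form a finite-dimensional $\CC^*$-stable space of analytic sections of a reflexive sheaf on the cone $S$. So they are sums of homogeneous sections, and are algebraic. Let $A$ be the algebra of all flat sections. It is isomorphic to the ring of a fiber of $r$. With $B=\Spec A$ we obtain
$$r^{-1}(T_{\reg})=(B\times S^\circ)/\Gamma.$$
In particular, $B$ has rational singularities. For $a\in A$, the field $H_a$ lies in $\cF$ and in the kernel of $dr$, so it is zero. Thus $E'$ kills $A$, and $E=D$ on $A$. So $B$ is a cone. Since $D$ kills $\cO(S)$, the semisimple part $E-D$ of $E'$ is the Euler field of $S$.

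\textbf{Step 4}: \textit{Splitting everywhere.}
We have $R\subset(A\otimes\cO(S))^\Gamma$, with the same fraction field. The larger ring is integral over $A^\Gamma\otimes\cO(T)$. So equality follows from normality once we show $A^\Gamma\subset R$.

Suppose $a\in A^\Gamma$ has a pole along a prime divisor $Z\subset Y$. Then $r(Z)\subset T_{\mathrm{sing}}$. All Hamiltonian fields kill $a$, so they are tangent to $Z$. The calibration $r^*\tau_T$ therefore has rank at least $2l$ on $Z$. But its restriction to $Z$ is generically pulled back from $r(Z)$, which has dimension less than $2l$. This is a contradiction.

Finally, divide $S$ and $\Gamma$ by the kernel of the action of $\Gamma$ on $B$.
\end{proof}

\section{Local structure of calibrated Poisson varieties}\label{sec.local}

\begin{thm}\label{poisson}
Let $(Y,y)$ be an algebraic singularity of klt type, with a holomorphic Poisson structure $\pi$ and a holomorphic calibration $\tau$. Then there is an isomorphism of analytic Poisson germs $Y\cong(B\times S)/G$. Here $B$ is a normal germ with zero bracket, $S$ is a symplectic cone with simply connected regular locus, and $G$ is a finite group acting diagonally. The action on $S$ is faithful, graded and symplectic.
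\end{thm}

We may assume $\pi\ne0$. By Theorem \ref{braun}, the universal cover of the regular locus extends to a finite quasi-\'etale cover of the germ. This cover is again algebraic and of klt type. So for the rest of the section we assume that \textit{the germ $Y_{\reg}$ is simply connected, and a finite group $G$ acts algebraically on $(Y,y)$, preserving $\pi$ and $\tau$}. It suffices to construct a $G$-equivariant Poisson isomorphism $Y\cong B\times S$. At the end we divide $B$ and $G$ by the kernel of the action on $S$.

\subsection{Degeneration to a cone}
Let $w$ be a $\ZZ$-valued valuation centered at $y$, with ideals $\fa_k=\{w\ge k\}$ and finitely generated graded ring. Put
$$\cY=\Spec\bigoplus_{k\in\ZZ}\fa_kt^{-k}\longrightarrow\mathbb A^1.$$
This family is trivial with fiber $Y$ over $t\ne0$. Its central fiber is $Y_0=\Spec\gr_w\cO_Y$, with vertex $o$. For a tensor $\eta$ on $Y_{\reg}$, let $w(\eta)$ be the largest $k$ such that $t^{-k}\eta$ is regular, as a relative tensor, at the general point of $Y_0$. The restriction $\ini(\eta)$ of $t^{-k}\eta$ to $Y_0$ is non-zero and homogeneous of weight $k$.

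\begin{prop}\label{degeneration}
There is a $G$-invariant $w$ such that $Y_0$ is a cone with rational singularities and $w(\pi)\geq-s$, where $s=w(\tau)$.
\end{prop}
\begin{proof}
We first pass to a Gorenstein singularity. Take $Y$ affine, and let
$$W=\Spec\bigoplus_{m\ge0}H^0(Y,-mK_Y).$$
The algebra is finitely generated by \cite{BCHM10}. Its $\Proj$ is a small modification $Y^+\to Y$ with klt singularities. The variety $W$ is a small contraction of the total space of the $\QQ$-line bundle $K_{Y^+}$. So $W$ is klt, and it contains the total space of $\omega_{Y_{\reg}}$ with complement of codimension at least two. In particular it has a nowhere vanishing volume form $\mathrm{vol}$. Let $N=\dim W$. The group $G\times\CC^*$ acts on $W$ and fixes the point $(y,0)$.

Hamiltonian fields act on $\omega_{Y_{\reg}}$ by the Lie derivative, and $h\mapsto L_{H_h}$ satisfies the Leibniz rule. This defines a bivector $\pi_W$ on $W$ that projects to $\pi$. Let $\eta=i_{\pi_W}\mathrm{vol}$, a reflexive $(N-2)$-form. The pairing of $\pi$ with $\tau$ is a non-zero constant, so $\tau\wedge\eta$ is a non-zero constant multiple of $\mathrm{vol}$.

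Let $v$ be the minimizer at $(y,0)$. Changing a form by an element of $\fm^j\Omega_W^{[p]}$, with $j\gg0$, does not affect the orders below, uniformly for valuations near $v$. So in computing them we may replace $\tau$ and $\eta$ by algebraic approximations. By Theorem \ref{xz},
$$A_W(v)\ \ge\ A_\tau(v)+A_\eta(v)\ \ge\ \Big(\frac2N+\frac{N-2}N\Big)A_W(v).$$
Hence $A_\tau+A_\eta=A_W$ at $v$. The weights of $v$ are rationally independent. So the three functions are linear with integer coefficients near $v$, and the equality holds in a neighborhood of $v$. Take a nearby rational point, and rescale it to the valuation $w$ of a prime divisor. Then $\gr_w\cO_W\cong\gr_v\cO_W$ has klt spectrum.

The valuation $v$ is $G\times\CC^*$-invariant by uniqueness. So we can lift homogeneous generators of $\gr_v$ to bases of finitely many invariant subspaces, each mapping injectively into one graded piece. For $w$ close to $v$, the valuation $w$ is constant on the non-zero vectors of each subspace, and these subspaces generate its filtration. Hence $w$ is invariant too.

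Let $\mathcal W$ be the degeneration of $W$ given by $w$, and put $s=A_\tau(w)$. At the general point of the central fiber, $\mathcal W$ is the deformation to the normal cone of the divisor \cite[\S2.1]{XZ26}. Therefore $t^{-s}\tau$ and $t^{-A_\eta(w)}\eta$ are regular there, and $t^{-A_W(w)}\mathrm{vol}$ is a generator. So $t^s\pi_W$ is regular.

Now restrict $w$ to $Y$. Then $\cY$ and $Y_0$ are the quotients of $\mathcal W$ and of its central fiber by $\CC^*$. So $Y_0$ has rational singularities \cite{Bou87}. The map $\mathcal W\to\cY$ is smooth at the general point of the central fiber. Hence $w(\tau)=s$ and $t^s\pi$ is regular on $\cY$.
\end{proof}

Restricting $t^s\pi$ and $t^{-s}\tau$ gives a Poisson structure $\pi_0$ on $Y_0$ and a calibration $\tau_0$, of weights $-s$ and $s$. The projector $Q$ specializes to the corresponding projector $Q_0$, which has the same rank. By Proposition \ref{graded},
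$$Y_0=(B_0\times S)/\Gamma.$$

\subsection{Removing the finite group}

\begin{prop}\label{nogroup}
The group $\Gamma$ is trivial.
\end{prop}
\begin{proof}
We first show that the regular locus of the germ $(\cY,o)$ is simply connected. Choose $x_i\in\fm_y$ whose initial forms generate $\gr_w\cO_Y$. Put $a_i=w(x_i)$ and $\psi=\sum|x_i|^{2a/a_i}$, where $a$ is a common multiple of the $a_i$. The functions $t$ and $t^{-a_i}x_i$ embed the germ $(\cY,o)$. So $o$ has a basis of neighborhoods whose parts outside $Y_0$ are
$$\{(x,t): 0<|t|<\epsilon,\ \psi(x)<\epsilon|t|^{2a}\}.$$
The regular locus of this set is homotopy equivalent to $Y_{\reg}\times S^1$. Its fundamental group is $\ZZ$, detected by the winding number of $t$. A small loop around the reduced divisor $Y_0$ has winding number one. So the group becomes trivial when $Y_0$ is put back.

Next we lift the cover $B_0\times S\to Y_0$, as in Grothendieck's local Lefschetz theorem. A non-trivial element of $\Gamma$ has fixed locus of codimension at least one in $B_0$ and at least two in $S$. So the non-free locus $Z\subset B_0\times S$ has codimension at least three.

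Let $\Lambda=\hO_{\cY,o}$. Let $A_1$ be the complete local ring of $B_0\times S$ at the vertex, and put $U_1=\Spec A_1\setminus Z$. The ring $A_1$ is a Cohen--Macaulay normal domain, so
$$H^0(U_1,\cO)=A_1,\qquad H^1(U_1,\cO)=0.$$
The \'etale $\Gamma$-torsor $U_1$ lifts uniquely to a torsor $U_k$ over the corresponding open subset of $\Spec\Lambda/t^k$. By the vanishing above, the maps $H^0(U_{k+1},\cO)\to H^0(U_k,\cO)$ are surjective with kernel $A_1$. Their inverse limit $A$ is $t$-adically complete and has no $t$-torsion, and $A/tA=A_1$. Hence $A$ is a normal local domain, finite over $\Lambda$, with $A^\Gamma=\Lambda$.

No non-trivial element of $\Gamma$ fixes a divisor of $\Spec A$ pointwise, since such a divisor meets $\Spec A_1$ in codimension at most one. By purity, $\Spec A$ restricts to a connected \'etale $\Gamma$-cover of the regular locus of $\Spec\Lambda$. This cover comes from the henselization of $\cO_{\cY,o}$, by Popescu's theorem \cite{Pop86} and smooth base change. So $\Gamma$ is a quotient of the fundamental group that we showed to be trivial.
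\end{proof}

Thus $\gr_w\cO_Y=\cO(B_0)\otimes\cO(S)$. We write $\cO(S)_j$ for the graded pieces of $\cO(S)$.

\subsection{A contracting vector field}
Let $\cO$ be the analytic local ring of $(Y,y)$ and $\hO$ its completion. By Lemma \ref{forms}(3), there is a reflexive $1$-form $\theta$ with $d\theta=s\tau$.

If $w(\theta)<s$, then $\ini(\theta)$ is closed. It has positive weight by Lemma \ref{forms}(2), so it is the differential of a homogeneous function. Subtracting the differential of a lift increases $w(\theta)$. We can therefore assume $w(\theta)=s$. One more correction of the same kind gives $\ini(\theta)=i_E\tau_0$. Finally we average $\theta$ over $G$.

Put $\xi=-H_\theta$. This is a $G$-invariant holomorphic vector field with
$$L_\xi\pi=-s\pi,\qquad w(\xi)=0,\qquad \ini(\xi)=Q_0(E).$$
It acts on the finite-dimensional quotients $\cO/\fa_k\cO$. By the last assertion of Proposition \ref{graded}, its generalized eigenspaces give a decomposition
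$$\hO=\prod_{j\ge0}\hO_j,\qquad \gr_w\hO_j=\cO(B_0)\otimes\cO(S)_j.$$
We have $\hO_i\hO_j\subset\hO_{i+j}$ and $\{\hO_i,\hO_j\}\subset\hO_{i+j-s}$. Each $\hO_j$ is free over $\hO_0$, with a basis lifting a basis of $\cO(S)_j$. The fiber of $\bigoplus\hO_j$ over the closed point of $\Spec\hO_0$ is the graded Poisson algebra $\cO(S)$.

\begin{lem}\label{casimir}
The subring $\hO_0$ is Poisson central and is killed by $\xi$.
\end{lem}
\begin{proof}
Let $h\in\hO_0$ and suppose $H_h\ne0$. Its initial form is a non-zero derivation of $\cO(B_0)\otimes\cO(S)$ that lowers the $S$-degree by $s$. It is fixed by $Q_0$, because $Q(H_h)=H_h$. So it is tangent to the factor $S$. Contracting it with the symplectic form of $S$ gives a non-zero element of $\cO(B_0)\otimes H^0(S,\Omega_S^{[1]})$ of $S$-degree zero. This contradicts Lemma \ref{forms}(2). Hence $H_h=0$, and $\xi(h)=\theta(H_h)=0$.
\end{proof}

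Let $I\subset\cO$ be the ideal generated by $\xi(\cO)$, and let $B\subset Y$ be the germ it defines. By Lemma \ref{casimir}, $I\hO=\prod_{j>0}\hO_j$. So $\hO_B\cong\hO_0$, and $B$ is reduced. The next lemma is the usual convergence argument in the Poincar\'e domain.

\begin{lem}\label{converge}
There is a $G$-equivariant holomorphic retraction $p:Y\to B$ such that $p^*\cO_B$ has completion $\hO_0$. For each $j$, the module $\cO_j=\cO\cap\hO_j$ is free over $\cO_B$ and has completion $\hO_j$.
\end{lem}
\begin{proof}
Let $z$ be a column of minimal generators of $I$, and write $\xi z=Pz$ with $P$ a matrix over $\cO$. The eigenvalues of $P(y)$ are positive integers. So for a suitable Hermitian norm we have $\operatorname{Re}\langle Pz,z\rangle\ge\frac12|z|^2$ near $y$. Along the flow $\varphi_u$ of $-\xi$, with $u\ge0$ real, this gives
$$|z\circ\varphi_u|\le e^{-u/2}|z|.$$
The speed of the flow is $O(|z|)$. So near $y$ the flow exists for all $u\ge0$, and it converges uniformly to a holomorphic retraction $p$ onto $B$. The functions in $p^*\cO_B$ are killed by $\xi$. This gives the first claim.

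Fix $j$ and $m>2j+2$. The module $\cO/I^m$ is finite over the henselian ring $\cO_B$, and $\xi$ acts on it $\cO_B$-linearly. So it decomposes according to the eigenvalues of $\xi$ at the closed point. The summand $V_j$ for the eigenvalue $j$ has completion $\hO_j$, and is therefore free.

Lift a basis of $V_j$ to a column $g$ of functions. Then $\xi g=Jg+\epsilon$, where $\epsilon$ has entries in $I^m$, the matrix $J$ has entries in $\cO_B$, and $j$ is the only eigenvalue of $J(y)$. Near $y$ we have
$$\frac{d}{du}\big(e^{uJ}\varphi_u^*g\big)=-e^{uJ}\varphi_u^*\epsilon=O\big(e^{(j+1-m/2)u}\big).$$
So $e^{uJ}\varphi_u^*g$ converges to a holomorphic column $g_\infty$, with $\xi g_\infty=Jg_\infty$ and $g_\infty\equiv g \pmod{I^m}$. Its entries lie in $\cO_j$. Thus the injection $\cO_j\to V_j$ is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
The algebra $\mathcal R=\bigoplus_j\cO_j$ is a flat graded Poisson $\cO_B$-algebra with closed fiber $\cO(S)$, and $G$ acts on it. We look for a $G$-equivariant graded Poisson homomorphism $\lambda:\cO(S)\to\mathcal R$ that lifts the identity.

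Suppose $\lambda$ is given modulo $\fm_B^i$. The obstruction to lifting it modulo $\fm_B^{i+1}$ is a first order Poisson deformation of $S$ with coefficients in $\fm_B^i/\fm_B^{i+1}$. It is $\CC^*$-invariant because $\cO_B$ lies in degree zero. So it vanishes by Theorem \ref{namikawa}. The degree zero component of a lift is again a lift. The graded lifts form an affine space, and the finite group $G$ has a fixed point in it. By induction we obtain a formal $\lambda$.

The homomorphism $\lambda$ is determined by the images of finitely many homogeneous generators. These lie in the modules $\cO_j$, which are finite over the analytic local ring $\cO_B^G$. The conditions on them are finitely many polynomial equations over that ring. By Artin's theorem \cite{Art68}, there is a convergent solution that lifts the identity.

By Nakayama's lemma, $\lambda$ induces isomorphisms $\cO_B\otimes\cO(S)_j\cong\cO_j$. So the equivariant Poisson map $Y\to B\times S$ given by $p$ and $\lambda$ is an isomorphism on completions, and hence on germs. It follows that $B$ is normal and that $S_{\reg}$ is simply connected.
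\end{proof}

\section{Proof of the main theorem}\label{sec.main}

Throughout this section $f:X\to Y$ is a fibration on a symplectic variety, $Y$ is affine, and $L$ is an $f$-ample divisor. We use the same letter for its pullback to finite covers.

\subsection{The birational factor}

\begin{thm}\label{twofactor}
Near any fiber, $f$ is the quotient of a product
$$\mu\times\rho:M\times\tS\to B\times S$$
by a finite group $G$ acting diagonally. Here $\mu$ is a coisotropic fibration, $S$ is the germ of a symplectic cone, and $\rho$ is projective, bimeromorphic and crepant. The maps $M\times\tS\to X$ and $B\times S\to Y$ are quasi-\'etale, and $\sigma$ pulls back to $\sigma_M+\rho^*\sigma_S$.
\end{thm}
\begin{proof}
By Proposition \ref{calibration} and Theorem \ref{poisson}, we may write $Y=(B\times S)/G$. We take for $S$ an invariant sublevel set of a homogeneous norm function. Then $S$ and its quotients by subgroups of $G$ are contractible.

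\textbf{Step 1}: \textit{Splitting over a large open set.}
Let $S^\circ\subset S_{\reg}$ be the locus where $G$ acts freely. The action is faithful and symplectic. So the complement of $S^\circ$ has codimension at least two, and $S^\circ$ is simply connected.

The space $X^\circ=X\times_Y(B\times S^\circ)$ is \'etale over $X$, and $X^\circ\to S^\circ$ is Poisson. The Hamiltonian fields of functions from $S^\circ$ define a flat connection on this map. It lifts the trivial connection on $B\times S^\circ$. Since $f$ is proper, parallel transport exists along all paths. Hence
$$X^\circ\cong M\times S^\circ\quad\text{over }B\times S^\circ,$$
where $M$ is a fiber and $\mu:M\to B$ is a fibration. The horizontal spaces are the symplectic complements of the fibers, and Hamiltonian flows preserve $\sigma$. Therefore $\sigma=\sigma_M+\sigma_S$, and $M$ is a symplectic variety. The bracket on $B$ is zero, so $\mu$ is coisotropic. The group $G$ preserves the connection, so it acts diagonally.

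Now divide $S$, $S^\circ$ and $G$ by the kernel of the action of $G$ on $M$, and keep the same notation. Then $G$ acts faithfully on $M$, and $S^\circ$ has finite fundamental group. Let $X'$ be the normalization of the main component of $X\times_Y(B\times S)$, with its map $f':X'\to B\times S$. It contains $M\times S^\circ$, and $X'/G=X$. Meromorphic functions extend across subsets of codimension two. So $X'$ is bimeromorphic to $M\times S$ over $B\times S$.

\textbf{Step 2}: \textit{The remaining divisors.}
Let $F\subset X'$ be a prime divisor outside $M\times S^\circ$. It is finite over a divisor of $X$, so $\sigma$ has generic rank $\dim X-2$ on $F$. By functoriality, this form is pulled back from the center of $F$ on $M\times S$. So the center has codimension at most two. It must therefore be $M\times Z$, for a component $Z$ of $S\setminus S^\circ$ of codimension two.

An element of $G$ that fixes $F$ pointwise fixes $M\times Z$ pointwise, and so is trivial. Hence $X'\to X$ is quasi-\'etale. In particular, $F$ is crepant over $M\times S$. At a general point of $M\times Z$, the space $M\times S$ is the product of a manifold and a Du Val singularity, whose crepant divisors are those of its minimal resolution. So as a valuation, $F=M\times D$ for a divisor $D$ over $S$. We denote the divisors of this kind by $F_i=M\times D_i$.

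\textbf{Step 3}: \textit{Splitting the polarization.}
Restrict $L$ to $\{m\}\times S^\circ$ for a general $m\in M$, and let $L_S$ be the closure of this divisor in $S$. Let $N$ be the transform of $L$ on $M\times S$, minus $\pr_S^*L_S$. We have $H^1(S^\circ,\QQ)=0$. By the K\"unneth formula, the rational class of $N$ on $M\times S^\circ$ is the pullback of the $\mu$-ample class $c_1(L|_M)$. By Lemma \ref{forms}(4), $N$ is $\QQ$-Cartier. After multiplying $L$ we may assume that it is Cartier. Since $S$ is contractible, the class of $N$ on $M\times S$ is also the pullback of $c_1(L|_M)$. So $N$ is ample for $\nu=\mu\times\mathrm{id}_S$.

Let $a_i$ be the coefficient of $F_i$ in $L$, minus $\ord_{F_i}N$. Define coherent sheaves of meromorphic functions on $S$ by
$$\cB_k=\{g:\ \operatorname{div}g+kL_S\ge0,\ \ \ord_{D_i}g+ka_i\ge0\text{ for all }i\}.$$
Comparing orders along all prime divisors of $X'$ gives
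\begin{equation}\label{sections}
f'_*\cO(kL)=\nu_*\big(\cO(kN)\otimes\pr_S^*\cB_k\big).
\end{equation}

Let $\mathcal I$ be the ideal of $\{m_0\}\times S$, for a point $m_0$ of the central fiber of $\mu$. For $k\gg0$, the sheaf $\mathcal I(kN)$ has no higher direct images under $\nu$. It is flat over $S$. By taking free resolutions, the vanishing persists after tensoring with the pullback of any coherent sheaf on $S$. So restriction to $\{m_0\}\times S$ maps \eqref{sections} onto $\cB_k$ for $k\gg0$, after trivializing $N$ there.

Hence a Veronese subalgebra of $\bigoplus\cB_k$ is finitely generated. Let $\rho:\tS\to S$ be its relative $\Proj$. On $M\times\tS$, the sum of $N$ and the tautological $\QQ$-divisor is ample over $B\times S$. By \eqref{sections}, its section algebra agrees with that of $L$ in all sufficiently divisible degrees. Therefore $X'\cong M\times\tS$. The statements on $\sigma$ and on the action hold on a dense open set, and so they hold everywhere. Since $X'$ is symplectic, $\rho$ is crepant.
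\end{proof}

\subsection{The compact factor}
Write $\tilde q(F)$ for the maximal irregularity of a quasi-\'etale cover of $F$. Let $F$ be projective, with canonical singularities and trivial canonical class. Then $F$ has a quasi-\'etale cover $A\times Z$, with $A$ abelian and $\tilde q(Z)=0$ \cite{Kaw85}, \cite[Corollary 3.6]{GKP16}. Such a $Z$ has no non-zero reflexive $1$-forms or vector fields. The next statement is global over $Y$. Its proof adapts arguments that are familiar in the projective case, as in \cite{Dru18}.

\begin{prop}\label{compact}
There is a quasi-\'etale cover $K\times X_2\to X$ by a product of symplectic varieties, with the following properties. The variety $K$ is a product of projective irreducible symplectic varieties. The map to $Y$ factors through a projective morphism $X_2\to Y$, and each component of its general fiber is a quasi-\'etale quotient of an abelian variety.
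\end{prop}
\begin{proof}
\textbf{Step 1}: \textit{Generic splitting.}
Let $F$ be the geometric generic fiber of $f$. Take a Galois quasi-\'etale cover $F'\to F$ of maximal irregularity, and consider the map $F\to\operatorname{Alb}(F')/\operatorname{Gal}(F'/F)$. Its general fibers are the images of the subvarieties $\{a\}\times Z$. This fibration does not depend on the choices, so it descends to the generic fiber. We obtain a dense open subset $X^\circ\subset X$ and a projective flat morphism $X^\circ\to T$ over $Y$, with $T$ smooth. Its fibers $K$ are normal and have $\tilde q(K)=0$.

The kernel of $\sigma|_F$ is spanned by the fields $H_{f^*\alpha}$, for covectors $\alpha$ in the kernel of $\pi$. These are global vector fields on $F$, so on $A\times Z$ they are tangent to $A$. On $A\times Z$ the form has no mixed terms. Hence $\sigma$ is non-degenerate on the fibers $K$.

The symplectic complements of the fibers define a connection on $X^\circ\to T$. Lifts of vector fields extend over the singular locus by normality. The connection is flat, since $K$ has no vector fields. Its holonomy preserves $c_1(L|_K)$, so it is finite. Thus there is a finite \'etale cover $T'\to T$, with group the holonomy group, such that
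$$X^\circ\times_TT'\cong K\times T',\qquad \sigma=\sigma_K+\sigma_{T'}.$$
The isomorphism is algebraic, since the scheme of polarized isomorphisms is finite \'etale. Let $X'$ be the normalization of $X$ in $K\times T'$.

\textbf{Step 2}: \textit{The cover $X'\to X$ is quasi-\'etale.}
The form $\sigma_K$ is invariant under the holonomy, so it descends to a rational form on $X$. It is regular on the product of a resolution of $K$ with a smooth compactification of $T'$ over $Y$. Hence it is regular on $X_{\reg}$, and so is $\sigma_{T'}=\sigma-\sigma_K$. These closed forms have ranks at most $\dim K$ and $\dim T$, and their sum is non-degenerate. So their kernels are complementary regular foliations, and $X_{\reg}$ is locally a product $U_K\times U_T$.

The fibers of $X^\circ\to T$ are closed in $X$. So $X_{\reg}\setminus X^\circ$ is a union of leaves in the $K$-direction. A divisor $D\subset X\setminus X^\circ$ therefore has the form $U_K\times D_T$ near its general point. Take a small loop $\gamma$ around $D_T$. The loops $\{x\}\times\gamma$, for $x\in U_K$, are closed horizontal lifts of one loop in $T$. So the holonomy of that loop is trivial, and $X'\to X$ is unramified over $D$.

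\textbf{Step 3}: \textit{The variety $X'$ is a product.}
We have $q(K)=0$. After shrinking $T$, we may therefore assume that $L$ is the closure of $L_K\times T'$ plus $\sum a_DD$, where $D$ runs over the prime divisors of $X'\setminus(K\times T')$. We may take $L_K$ very ample. If $g_i\in\CC(K)$ are linearly independent over $\CC$ and $h_i\in\CC(T')$, the local product structure gives
$$\ord_D\Big(\sum g_ih_i\Big)=\min_i\ord_D(h_i).$$
Hence the direct image of $\cO(kL)$ on $Y$ is $H^0(K,kL_K)\otimes\mathcal C_k$, for a graded $\cO_Y$-algebra $\bigoplus\mathcal C_k$. Evaluation at a point of $K$ exhibits $\bigoplus\mathcal C_k$ as a quotient of the section algebra of $L$, so it is finitely generated. Therefore $X'=K\times X_2$, where $X_2=\Proj\bigoplus\mathcal C_k$. Both factors are symplectic.

Let $F_2$ be a component of a general fiber of $X_2\to Y$. Then $K\times F_2$ is quasi-\'etale over a general fiber of $f$. So $\tilde q(F_2)=\tilde q(F)=\dim F_2$, and $F_2$ has a quasi-\'etale cover by an abelian variety. Finally, replace $K$ by its Beauville--Bogomolov cover \cite[Theorem 1.5]{HP19}. It has no abelian factor since $\tilde q(K)=0$, and no strict Calabi--Yau factor since it is symplectic.
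\end{proof}

\subsection{Dimensions of fibers}
The two parts of the next lemma follow the arguments of Matsushita \cite{Mat00} and Kaledin \cite{Kal06}.

\begin{lem}\label{dims}
In Theorem \ref{twofactor}, the fibration $\mu$ is equidimensional. For any two strata $\Lambda,\Lambda'$ of $\tS$ we have $2\dim\Lambda\times_S\Lambda'\le\dim\Lambda+\dim\Lambda'$.
\end{lem}
\begin{proof}
Let $d$ be the dimension of a general fiber of $\mu$. This fiber is coisotropic, so $\sigma_M$ has rank $2k=2d-\dim M$ on it. Let $\hat\mu:\hat M\to B$ be the composition with a projective resolution. The class of $\bar\sigma_M^{k+1}$ in $R^{2k+2}\hat\mu_*\cO_{\hat M}$ vanishes generically.

Since $M$ has rational singularities and trivial canonical sheaf, we have $R^i\hat\mu_*\cO_{\hat M}\cong R^i\hat\mu_*\omega_{\hat M}$. These sheaves are torsion-free \cite{Kol86,Tak95}, so the class is zero. By Hodge theory, $\sigma_M^{k+1}$ vanishes on every smooth projective variety that maps into a fiber of $\hat\mu$.

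Let $Z$ be a component of a fiber of $\mu$, and let $\Lambda$ be the stratum of $M$ containing its general point. By functoriality, $\sigma_M$ has rank at most $2k$ on $Z\cap\Lambda$. Since $\Lambda$ is symplectic,
$$2\dim Z\le 2k+\dim\Lambda\le 2d.$$

For the second claim, recall that the form of $\tS$ is pulled back from $S$. So the symplectic form $\sigma_\Lambda-\sigma_{\Lambda'}$ of $\Lambda\times\Lambda'$ vanishes on $\Lambda\times_S\Lambda'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the cover $K\times X_2\to X$ of Proposition \ref{compact}, and let $X_2\to Y_2\to Y$ be the Stein factorization. Apply Theorem \ref{twofactor} to $X_2\to Y_2$ at a point over $y$. This gives the diagram. The general fibers of $\mu$ are those of $X_2\to Y_2$, and $\mu$ is equidimensional by Lemma \ref{dims}.

If $\sigma$ vanishes on the general fiber of $f$, then $K$ is a point. The general fiber of $\mu$ is then both isotropic and coisotropic, so it is Lagrangian. If $X$ is smooth, the cover is \'etale by purity, and all three factors are smooth.
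\end{proof}

\begin{eg}\label{sharp}
(1) \textit{A cover is needed.} Let $C$ be an elliptic curve. Let $\ZZ/2$ act on $C$ by a non-trivial translation and on $\PP^1$ by a non-trivial involution. Let $f$ be the affinization of $(T^*C\times T^*\PP^1)/(\ZZ/2)$. Its base is the product of a line and an $A_3$-singularity. Its central fiber is irreducible, so the minimal resolution of that singularity is not a factor of $f$.

(2) \textit{Coisotropic factors are needed.} Let $A$ be a simple abelian threefold with linear coordinates $z_i$. Give $A\times\CC$ the form $dz_1\wedge dz_2+dz_3\wedge dt$, and project to $\CC$. No \'etale cover splits into a compact factor and a Lagrangian fibration, since its fibers are simple abelian threefolds.

(3) \textit{Properness is not enough.} Let $\Gamma\subset\mathrm{SL}_2(\CC)$ be a cocompact lattice. The moment map $T^*(\Gamma\backslash\mathrm{SL}_2(\CC))\to\mathfrak{sl}_2^*$ is proper with connected fibers. Its base is smooth, but the Poisson bracket there does not have constant rank.
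\end{eg}

\section{Applications}\label{sec.app}

\subsection{The canonical factorization}

\begin{thm}\label{factor}
Let $f:X\to Y$ be a fibration on a symplectic variety, with general fiber of dimension $d$.
\begin{enumerate}
\item There is a factorization $X\to X_1\to Y$ through a symplectic complex space. The first map is bimeromorphic, crepant and semismall. The second is locally projective and equidimensional. Every bimeromorphic morphism from $X$ onto a normal space that is locally projective and equidimensional over $Y$ factors through $X_1$.
\item We have $\dim X\times_YX=\dim X+d$.
\item If $Y$ is smooth, then $f$ is flat.
\item If $X$ is smooth, then $Y$ is locally a finite quotient of the product of a manifold and a symplectic cone that has a symplectic resolution at its vertex.
\end{enumerate}
\end{thm}
\begin{proof}
We use the local form of Theorem \ref{twofactor}.

(1) Locally put $X_1=(M\times S)/G$. The two maps have the stated properties by Lemma \ref{dims}. We prove the universal property over every open subset of the local base. This also shows that the local models glue.

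Take another model as in the statement, and pull back a relatively ample class to $M\times\tS$. Since $S$ has rational singularities, $H^1(\tS_x,\QQ)=0$ for every $x\in S$. So on a fiber $M_b\times\tS_x$ this class is a sum $\lambda_M+\lambda_S$. Its $d$-th power has positive degree on general fibers. By specialization, $\lambda_M^d\cdot Z>0$ for some component $Z$ of $M_b$.

Let $C\subset\tS_x$ be a curve. The image of $Z\times C$ in the other model has dimension at most $d$. Hence
$$0=(\lambda_M+\lambda_S)^{d+1}\cdot(Z\times C)=(d+1)(\lambda_M^d\cdot Z)(\lambda_S\cdot C).$$
So $\lambda_S\cdot C=0$. The other morphism therefore contracts all fibers of $X\to X_1$, and it factors through $X_1$.

(2) Locally, $X\times_YX$ is a union of finite images of $(M\times_BM)\times(\tS\times_S\tS)$. By Lemma \ref{dims}, this space has dimension $\dim M+d+\dim S$.

(3) The quasi-\'etale map $B\times S\to Y$ is \'etale, so $S$ is smooth. The crepant map $\rho$ is then an isomorphism, and $f$ is equidimensional. It is flat because $X$ is Cohen--Macaulay.

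(4) Both $M$ and $\tS$ are smooth. Since $\mu$ is equidimensional, a general smooth germ of dimension $\dim B$ through a point of the central fiber is finite over $B$. A normal germ that is a finite image of a smooth germ is a quotient singularity \cite[Theorem 1.2]{Xu26}; see also \cite{Liu26}. So the universal quasi-\'etale cover of $B$ is smooth. The lifts of the elements of $G$ to this cover form a finite group, which gives the claim.
\end{proof}

\subsection{Perverse-Hodge complexes}
Let $f$ be any fibration on a symplectic variety $X$ of dimension $2n$. By Saito's decomposition theorem \cite{Sai88,Sai90},
$$Rf_*\ic_X(n)\cong\bigoplus_i\cP_i(f)[-i]$$
for pure Hodge modules $\cP_i(f)$. With the indexing of \cite{Sch23,Xin25}, the perverse-Hodge complexes are $G_{i,k}(f)=\gr^F_{-k}\dr(\cP_i(f))[-i]$.

\begin{cor}\label{PH}
In the setting of Theorem \ref{twofactor}, let $q:B\times S\to Y$ be the quotient map. Then
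$$\cP_i(f)\cong\Big(q_*\big(\cP_i(\mu)\boxtimes\cP_0(\rho)\big)\Big)^G,\qquad
G_{i,k}(f)\cong\Big(q_*\bigoplus_jG_{i,k-j}(\mu)\boxtimes G_{0,j}(\rho)\Big)^G.$$
In particular, $\cP_i(f)=0$ whenever $|i|$ exceeds the dimension of the general fiber.
\end{cor}
\begin{proof}
The complex $\ic_{\tS}$ is constructible for the symplectic stratification. By Lemma \ref{dims}, $\rho$ is semismall on each stratum. So $R\rho_*\ic_{\tS}$ satisfies the support condition for perverse sheaves. It is self-dual, and hence perverse. Thus $\cP_i(\rho)=0$ for $i\ne0$.

The Hodge module $\ic_X$ is the $G$-invariant part of the direct image of $\ic_M\boxtimes\ic_{\tS}$. This gives the first formula. The second follows because $\gr^F\dr$ commutes with proper direct images and with external products. The last claim holds because $\mu$ is equidimensional.
\end{proof}

\begin{rem}
Suppose that $X$ and $B$ are smooth and that the general fiber is isotropic. Then Schnell's theorem \cite{Sch23} applies to $\mu$, and it gives
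$$G_{i,k}(\mu\times\rho)\cong\bigoplus_jG_{k-j,i}(\mu)\boxtimes G_{0,j}(\rho).$$
This is the form that the perverse-Hodge symmetry takes for such a fibration. It exchanges the perverse degree with the part of the Hodge degree that comes from $M$.
\end{rem}

\section{Further questions}

\begin{ques}
Does Theorem \ref{main} hold for proper K\"ahler morphisms from symplectic complex spaces?
\end{ques}
Proposition \ref{calibration} needs only a K\"ahler form. We used algebraicity in \S\ref{sec.local}, and an ample divisor in \S\ref{sec.main}.

\begin{ques}
Is there a perverse-Hodge symmetry for coisotropic fibrations that are not Lagrangian?
\end{ques}
By Theorem \ref{main} and Corollary \ref{PH}, these are the only fibrations whose Hodge theory is not reduced to the compact, Lagrangian and birational cases.

\begin{ques}
Do the local gradings by $j$ in Corollary \ref{PH} come from a global filtration of $G_{i,k}(f)$?
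\end{ques}

\end{document}
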